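# Detectability and exponential stability of nonlinear filters

Claude

*Autonomous unpublished manuscript*

**Abstract.** When the signal noise is controllable, the Kalman filter is exponentially stable exactly when the model is detectable. We prove nonlinear versions of this theorem for nondegenerate observations.

The filter of every geometrically ergodic signal is exponentially stable, and polynomial mixing rates pass from signal to filter with the same exponent. For signals that converge geometrically to finitely many ergodic classes, exponential stability is equivalent to detectability. For locally controllable signals that may be unstable, including all uniformly elliptic diffusions with Lipschitz coefficients and bounded diffusion matrix, it is equivalent to a mean-square form of detectability. For diffusions, this condition follows from a standard deterministic notion of nonlinear detectability. All proofs rest on one inequality for two posterior samples.

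## 1. Introduction

Kim and Mehta [11] extended Kalman's duality between filtering and control to nonlinear models. A main motivation was a stability theory parallel to the linear one, whose complete resolution they left open. The best results I know are the following.

* **Ergodic signals, without rates.** Van Handel [22] proved that the filter is stable if the signal is ergodic in total variation and the observations are nondegenerate. The proof gives no rate. Nondegeneracy cannot be dropped [10].
* **Ergodic signals, with rates.** Known rates require more than ergodicity, typically pointwise bounds on transition densities. These are imposed globally in [1, 3, 4]. They are imposed locally, together with recurrence or tail conditions, in [5, 7, 13].
* **Detectability.** For finite state spaces, stability is equivalent to detectability [23], and the ergodic Wonham filter is almost surely exponentially stable [2]. Mehta [15] recently proved finite-state stability under detectability by duality. The rates in [12, 15] are expressed through a Poincaré constant of the filter.
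* **Unstable signals.** Uniform observability gives weak stability without a rate [24]. Rates are known for sufficiently informative observations or special structure [6, 7, 21]. For *linear* detectable models with non-Gaussian priors, weak stability is due to Ocone and Pardoux [19]. Nguyen and Park [17] recently proved exponential stability for such models in total variation, Wasserstein distance and $\chi^p$-divergence, and left the nonlinear case open.

Theorems 1 and 2 give rates under assumptions on the ergodicity of the signal alone. Theorems 1 and 3 characterize exponential stability in two general nonlinear classes. Theorem 4 treats unstable, partially observed nonlinear diffusions.

The exponential rates are not optimized and depend on the observation model. The prior may be wrong, but the dynamics and the observation model are assumed correct.

## 2. Setting and results

Time is discrete or continuous. The signal $X$ is a Markov process on a standard Borel space $E$, with transition kernels $P_t$. Write $Y_{s,t}$ for the observations made during $(s,t]$. They take values in a standard Borel space, and $Y_{0,s+t}=(Y_{0,s},Y_{s,s+t})$. Given the joint past $\mathcal F_s$, the pair $(Y_{s,s+t},X_{s+t})$ has law $Q_t(X_s,\cdot)$.

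We always assume that the observations are **nondegenerate**:
$$Q_t(a;dy,db)=g_t(a,y,b)\,\varphi_t(dy)\,P_t(a,db),\qquad g_t>0,\tag{1}$$
where the $\varphi_t$ are probability measures with $\varphi_{s+t}=\varphi_s\otimes\varphi_t$. All densities of kernels are taken jointly measurable.

Condition (1) holds for every discrete-time hidden Markov model with a positive observation density. It also holds for the white noise model
$$dZ_t=h(X_t)\,dt+dW_t,\qquad Y_{s,t}=(Z_u-Z_s)_{s<u\le t},$$
whenever $W$ is a Brownian motion independent of $X$ and $\int_0^t|h(X_s)|^2ds<\infty$ almost surely. This is the Cameron–Martin theorem, with $\varphi_t$ the Wiener measure.

Let $\mathbf P^\nu$ be the law of the model with $X_0\sim\nu$, and $\mathbf P^\nu_Y$ the law of the entire observation record. The filter is $\pi_t^\nu=\mathbf P^\nu(X_t\in\cdot\mid Y_{0,t})$. By (1), it is defined almost surely under every prior. A superscript $x$ stands for $\delta_x$, and $\|\mu-\nu\|=\sup_A|\mu(A)-\nu(A)|$.

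We measure forgetting by comparison with the filter that knows the initial state:
$$\Delta_t(\nu)=\mathbf E^\nu\|\pi_t^{X_0}-\pi_t^\nu\|.$$
Since $\pi_t^\mu=\mathbf E^\mu[\pi_t^{X_0}\mid Y_{0,t}]$, convexity gives
$$\mathbf E^\mu\|\pi_t^\mu-\pi_t^\nu\|\le\int\mathbf E^x\|\pi^x_t-\pi_t^\nu\|\,\mu(dx).\tag{2}$$
The right side is at most $L\Delta_t(\nu)$ if $\mu\le L\nu$. It tends to zero if $\mu\ll\nu$ and $\Delta_t(\nu)\to0$. Inequality (2) also holds for the squared Wasserstein distance $\mathcal W_2^2$.

### Recurrent signals

**(G)** There are a time $\tau>0$, a measurable $V:E\to[1,\infty)$, mutually singular $P_\tau$-invariant probability measures $\bar\mu_1,\dots,\bar\mu_k$ with $\bar\mu_i(V)<\infty$, measurable weights $w_i(x)\ge0$ with sum one, and $C_0,\gamma>0$ such that
$$\Big|P_{n\tau}\psi(x)-\sum_iw_i(x)\bar\mu_i(\psi)\Big|\le C_0e^{-\gamma n}V(x)\qquad\text{for all }x,\ n\ge 1,\ |\psi|\le V.$$

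For $k=1$ this is geometric ergodicity in its usual $V$-uniform form [16]. Every finite Markov chain satisfies (G) with $V=1$.

**Theorem 1.** *Under (G), the following are equivalent.*

1. *The model is detectable: $\mathbf P_Y^\mu=\mathbf P_Y^\nu$ implies $\|\mu P_t-\nu P_t\|\to0$.*
2. *The laws $\mathbf P_Y^{\bar\mu_1},\dots,\mathbf P_Y^{\bar\mu_k}$ are distinct.*
3. *There are $C,c>0$ such that, for all priors $\nu$ and all $t$,*
$$\Delta_t(\nu)\le C\int\min\{1,e^{-ct}V\}\,d\nu .$$
4. *$\mathbf E^\mu\|\pi_t^\mu-\pi_t^\nu\|\to0$ whenever $\mu\ll\nu$.*

*In particular, the filter of every geometrically ergodic signal is exponentially stable.*

**Theorem 2.** *Let $\bar\mu$ be an invariant probability measure of any signal, and let $\beta(t)=\int\|P_t(x,\cdot)-\bar\mu\|\,\bar\mu(dx)$. If $\beta(t)=O(t^{-q})$ for some $q>0$, then $\Delta_t(\bar\mu)=O(t^{-q})$.*

The exponent is best possible, because $\Delta_t(\bar\mu)=\beta(t)$ when the observations are pure noise.

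### Signals that need not be recurrent

Now let $E$ be a separable Hilbert space. Write $\operatorname{var}\nu=\min_z\int|x-z|^2\nu(dx)$, and let $\hat X_t^\nu$ be the mean of $\pi_t^\nu$. Let $\mathsf D$ denote relative entropy.

**(H1)** For each $T$ there are uniformly Lipschitz maps $\phi_t:E\to E$, $t\le T$, with $\sup_{t\le T}\sup_x\mathbf E^x|X_t-\phi_t(x)|^4<\infty$.

**(H2)** For some $t_0>0$ and every $R$, $\ \sup_{|x-x'|\le R}\mathsf D\big(Q_{t_0}(x,\cdot)\,\|\,Q_{t_0}(x',\cdot)\big)<\infty$.

Condition (H2) plays the role of controllability by the signal noise. The signal may diverge exponentially fast.

**Theorem 3.** *Assume (H1) and (H2).*

**(a)** *Suppose that some estimators $z_t=z_t(Y_{0,t})$ satisfy $\lim_{R\to\infty}\sup_t\mathbf P^\nu(|X_t-z_t|>R)=0$. Then $\Delta_t(\nu)\to0$.*

**(b)** *The following are equivalent, where $\nu$ ranges over all priors of finite variance.*

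1. *(Mean-square detectability.) There are $T>0$, $\theta\in(0,1)$ and $K$ such that*
$$\mathbf E^\nu\operatorname{var}\pi_T^\nu\le\theta\operatorname{var}\nu+K.\tag{3}$$
2. *(An observer exists.) There are $T>0$, $\theta\in(0,1)$ and $K$ such that for each $z\in E$ some estimator $S^z=S^z(Y_{0,T})$ satisfies $\mathbf E^x|X_T-S^z|^2\le\theta|x-z|^2+K$ for all $x$.*
3. *(Exponential stability.) There are $C,c>0$ such that*
$$\Delta_t(\nu)+\mathbf E^\nu\mathcal W_2^2(\pi_t^{X_0},\pi_t^\nu)\le Ce^{-ct}(1+\operatorname{var}\nu).$$
4. *There is a function $\varepsilon(t)\to0$ such that $\mathbf E^\nu|\hat X_t^{X_0}-\hat X_t^\nu|^2\le\varepsilon(t)(1+\operatorname{var}\nu)$.*

The constant $K$ in (3) is arbitrary. Thus it suffices that the observations reduce very large uncertainty by a fixed factor.

Next consider the diffusion model on $\mathbb R^d$,
$$dX_t=f(X_t)\,dt+\sigma(X_t)\,dB_t,\qquad dZ_t=h(X_t)\,dt+dW_t,$$
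with independent Brownian motions $B,W$ and globally Lipschitz $f,\sigma,h$. Let $\phi_t$ be the flow of $\dot x=f(x)$.

**Theorem 4.** *Suppose that one of the following holds:*

* **(E)** *$\sigma$ is bounded and $\sigma\sigma^\top$ is uniformly positive definite;*
* **(L)** *$\sigma$ is constant and $f(x)=Ax+\sigma f_0(x)$, with $f_0$ Lipschitz and $(A,\sigma)$ controllable.*

*Then (H1) and (H2) hold. Suppose also that there are $T>0$, $\theta\in(0,1)$ and $K$ such that, for all $x,x'$,*
$$|\phi_T(x)-\phi_T(x')|^2\le\theta|x-x'|^2+K\int_0^T|h(\phi_s(x))-h(\phi_s(x'))|^2ds+K.\tag{4}$$
*Then all the conditions of Theorem 3(b) hold.*

*Condition (4) holds if $f(x)-Ax$ and $h(x)-Hx$ are bounded for some detectable pair $(A,H)$. For linear models of type (L), condition (3) is equivalent to detectability of $(A,H)$.*

Condition (4) concerns only the noise-free system. It is a weak form of exponential incremental output-to-state stability, the notion of detectability used in deterministic estimation (see [20]). Neither the noise nor the nonlinearity needs to be small.

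**Corollary 5.** *Assume one of the following:*

* *the conditions of Theorem 1 hold, $\mu(V)+\nu(V)<\infty$, and either $k=1$ or $\mu\ll\nu$;*
* *the conditions of Theorem 3(b) hold, and $\mu,\nu$ have finite variance.*

*Then, along integer times,*
$$\limsup_{n\to\infty}\frac1n\log\|\pi_n^\mu-\pi_n^\nu\|\le-c\qquad\mathbf P^\mu\text{-a.s.}$$
*In the second case the same bound holds for $\mathcal W_2^2$.*

### Method

Draw two independent signal paths from the posterior. Each path, together with the observations, has the law of the original model. So if the original model can regenerate on more than two thirds of the time blocks, the two paths can regenerate simultaneously on a third of them.

Doubling the conditional signal and counting favourable times comes from Kleptsyna and Veretennikov [13]; see also [5, 7]. Those works use two-sided bounds on the transition kernel. Lemma 1 needs only a lower bound, which may depend on the observations and is evaluated along the sampled paths. Lemmas 2, 4 and 5 show that such lower bounds exist automatically. They adapt Nummelin splitting [18] and the two-step argument behind the existence of small sets [9].

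## 3. Three general lemmas

A **regeneration of length $t$** is a measurable function $r(a,y,b)\in[0,1]$ such that, for some measurable $\alpha\ge0$ and some finite measure $\Gamma$,
$$r(a,y,b)\,Q_t(a;dy,db)=\alpha(a,y)\,\Gamma(dy,db)\qquad\text{for all }a.\tag{5}$$
The zero function is a regeneration.

Fix a prior $\nu$ and times $0=s_0<\dots<s_N=t$. Let the **replica** $X'$ be a conditionally independent copy of $(X_{s_j})_j$ given $Y_{0,t}$. Then $(X',Y_{0,t})$ and $(X,Y_{0,t})$ have the same law at these times.

Assign a regeneration to each interval of the partition. It may be selected from a countable family by a measurable function of $Y_{0,t}$. Let $r_j$ be its value at $(X_{s_{j-1}},Y_{s_{j-1},s_j},X_{s_j})$, let $r_j'$ be the corresponding value for $X'$, and put
$$\Pi=\prod_{j=1}^N(1-r_jr_j').$$

**Lemma 1.** *We have $\Delta_t(\nu)\le\mathbf E\,\Pi$. If $E$ is a separable Hilbert space, then also*
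$$\mathbf E^\nu\mathcal W_2^2(\pi_t^{X_0},\pi_t^\nu)\le\mathbf E\big[|X_t-X_t'|^2\,\Pi\big].$$

*Proof.* In (5), let $\lambda^y(db)$ be the conditional law of $b$ given $y$ under $\Gamma$. By (1), for each $a$ and $\varphi$-almost every $y$, the measure $r(a,y,b)g(a,y,b)P(a,db)$ is a multiple of $\lambda^y$. Set $r=0$ on the measurable set of exceptional pairs $(a,y)$. Almost surely this changes no $r_j$ or $r_j'$.

Fix the observations $y=(y_1,\dots,y_N)$, and write $r_j(a,b)$ for the selected regenerations at these observations. Put
$$\mathsf K_j(a,db)=g_{s_j-s_{j-1}}(a,y_j,b)P_{s_j-s_{j-1}}(a,db),\qquad u_j=\mathsf K_{j+1}\cdots\mathsf K_N1>0.$$
By Bayes' formula, for almost every $y$ the conditional signal is a Markov chain on the sets $\{u_j<\infty\}$, with kernels
$$\mathsf M_j(a,db)=\mathsf K_j(a,db)\,u_j(b)/u_{j-1}(a).$$
As $a$ varies, the finite measures $r_j(a,b)\mathsf M_j(a,db)$ are multiples of one measure. Hence
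$$r_j(a,b)\,r_j(a',b')\,\mathsf M_j(a,db)\,\mathsf M_j(a',db')$$
is symmetric in $(b,b')$. It therefore integrates every bounded antisymmetric function to zero.

For a measurable set $A$, let $\Psi_N(b,b')=1_A(b)-1_A(b')$ and $\Psi_{j-1}=(\mathsf M_j\otimes\mathsf M_j)\Psi_j$. Each $\Psi_j$ is antisymmetric, so
$$\Psi_{j-1}(a,a')=\iint\big(1-r_j(a,b)r_j(a',b')\big)\Psi_j(b,b')\,\mathsf M_j(a,db)\,\mathsf M_j(a',db').$$
Iterating this identity and averaging over $X_0'$ gives
$$\pi_t^{X_0}(A)-\pi_t^\nu(A)=\mathbf E\big[(1_A(X_t)-1_A(X_t'))\,\Pi\mid X_0,Y_{0,t}\big].$$

Define $\kappa(db,db')=\mathbf E[\Pi;\,X_t\in db,\,X_t'\in db'\mid X_0,Y_{0,t}]$, with marginals $\kappa_1,\kappa_2$. We have shown that $\pi_t^{X_0}-\kappa_1=\pi_t^\nu-\kappa_2$. This measure is nonnegative because $\Pi\le1$. Placing it on the diagonal and adding $\kappa$ gives a coupling of the two filters, which proves both bounds. ∎

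Suppose that $n$ of the intervals are designated and $\delta>0$ is fixed. Call a designated interval **bad** if $r_j<\delta$. Let $\mathcal B$ be the event that at least $n/3$ of them are bad, and $\mathcal B'$ the same event for the replica. Outside $\mathcal B\cup\mathcal B'$, at least $n/3$ intervals have $r_jr_j'\ge\delta^2$. Therefore
$$\Pi\le e^{-\delta^2n/3}+1_{\mathcal B}+1_{\mathcal B'},\qquad \Delta_t(\nu)\le\mathbf E\,\Pi\le e^{-\delta^2n/3}+2\mathbf P^\nu(\mathcal B).\tag{6}$$
The probability on the right involves no conditioning on the observations.

**Lemma 2.** *Let $\Lambda_1,\Lambda_2$ be probability measures and $\ell_1,\ell_2\ge0$ measurable functions with $Q_m(a,\cdot)\ge\ell_i(a,\cdot)\Lambda_i$ for all $a$ and $i=1,2$. Write $\Lambda_1(dy_1,d\xi)=\Lambda_1^Y(dy_1)\rho^{y_1}(d\xi)$ and $\Lambda=\Lambda_1^Y\otimes\Lambda_2$. For $\eta>0$ define*
$$G_1=\big\{(a,y_1):\rho^{y_1}\{\xi:\ell_1(a,y_1,\xi)<\eta\}\le\tfrac13\big\},$$
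$$G_2=\big\{(y_1,y_2,b):\rho^{y_1}\{\xi:\ell_2(\xi,y_2,b)<\eta\}\le\tfrac13\big\}.$$
*Then there is a regeneration $r$ of length $2m$ such that, with $y=(y_1,y_2)$,*
$$r(a,y,b)\,Q_{2m}(a;dy,db)=\frac{\eta^2}{3}\,1_{G_1}(a,y_1)\,1_{G_2}(y,b)\,\Lambda(dy,db).\tag{7}$$

*Proof.* By the Markov property,
$$Q_{2m}(a;dy,db)\ge\Big(\int\ell_1(a,y_1,\xi)\,\ell_2(\xi,y_2,b)\,\rho^{y_1}(d\xi)\Big)\Lambda(dy,db).$$
If $(a,y_1)\in G_1$ and $(y,b)\in G_2$, both factors are at least $\eta$ on a set of $\rho^{y_1}$-measure at least $1/3$. So the right side of (7) is at most $Q_{2m}(a,\cdot)$. Take $r$ to be its density. ∎

**Lemma 3.** *Let $V_j\ge0$ and $I_j\in\{0,1\}$ be adapted to a filtration $(\mathcal G_j)$, and let $K\ge1$. Suppose that*
$$\mathbf E[V_{j+1}\mid\mathcal G_j]\le V_j/4+K,$$
*and that $\mathbf P(I_{j+1}=1\mid\mathcal G_j)\le1/20$ on $\{V_j\le100K\}$. Then*
$$\mathbf E\big[40K+V_n;\ I_1+\dots+I_n\ge n/3\big]\le0.9^n\,(40K+\mathbf EV_0).$$

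*Proof.* The quantity $\mathbf E[2^{I_{j+1}}(40K+V_{j+1})\mid\mathcal G_j]$ is at most $44K+V_j/2$ if $V_j\le100K$, and at most $82K+V_j/2$ otherwise. In both cases it is at most $1.1\,(40K+V_j)$. Iterate, and use $1.1\cdot2^{-1/3}<0.9$. ∎

## 4. Proofs of Theorems 1 and 2

**Lemma 4.** *Suppose $\bar\mu P_m=\bar\mu$, and let $\beta=\int\|P_m(a,\cdot)-\bar\mu\|\,\bar\mu(da)$. For every $\varepsilon>0$ there are $\delta>0$ and a regeneration $r$ of length $2m$ with*
$$\mathbf P^{\bar\mu}\big(r(X_0,Y_{0,2m},X_{2m})<\delta\big)\le9\beta+\varepsilon.$$

*Proof.* Let $p(a,\cdot)$ be the density of the part of $P_m(a,\cdot)$ that is absolutely continuous with respect to $\bar\mu$. Since $\|P_m(a,\cdot)-\bar\mu\|=\int(1-p(a,\cdot))^+d\bar\mu$, we have $(\bar\mu\otimes\bar\mu)(p=0)\le\beta$. By Markov's inequality, each of the sets
$$A_1=\{a:\bar\mu(p(a,\cdot)=0)\le\tfrac14\},\qquad A_2=\{b:\bar\mu(p(\cdot,b)=0)\le\tfrac14\}$$
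has $\bar\mu$-measure at least $1-4\beta$.

Apply Lemma 2 with $\Lambda_1=\Lambda_2=\varphi_m\otimes\bar\mu$ and $\ell_i(a,y,b)=g_m(a,y,b)p(a,b)$. Recall that $g_m>0$. So if $a\in A_1$ and $b\in A_2$, then for every $y$ we have $(a,y_1)\in G_1$ and $(y,b)\in G_2$ once $\eta$ is small enough. Both $X_0$ and $X_{2m}$ have law $\bar\mu$. We can therefore fix $\eta$ so that both indicators in (7) equal one with $\mathbf P^{\bar\mu}$-probability at least $1-8\beta-\varepsilon/2$.

Let $N_a$ be the set of $(y,b)$ for which both indicators equal one but $r(a,y,b)=0$. By (7), it is null for $\Lambda=\varphi_{2m}\otimes\bar\mu$. Hence its section at $b$ is $\varphi_{2m}$-null for all $b$ outside a $\bar\mu$-null set $S_a$. By (1),
$$Q_{2m}(a,N_a)\le P_{2m}(a,S_a)\le\|P_{2m}(a,\cdot)-\bar\mu\|\le\|P_m(a,\cdot)-\bar\mu\|.$$
Thus $\mathbf P^{\bar\mu}(r=0)\le9\beta+\varepsilon/2$. Now take $\delta$ small. ∎

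**Proof of Theorem 1.** The implication 1⇒2 follows from invariance and mutual singularity. The implication 3⇒4 follows from (2) and dominated convergence.

For 4⇒1, suppose $\mathbf P_Y^\mu=\mathbf P_Y^\nu$ and put $\lambda=(\mu+\nu)/2$. Then $\mu P_t-\lambda P_t=\mathbf E^\mu[\pi_t^\mu-\pi_t^\lambda]$, which tends to zero in norm.

It remains to prove 2⇒3. Put $K=\max_i\bar\mu_i(V)$. Integrating (G) against $\bar\mu_i$ gives $\bar\mu_i=\sum_j\bar\mu_i(w_j)\bar\mu_j$, so $w_i=1$ almost everywhere for $\bar\mu_i$. Hence
$$\int\|P_{n\tau}(a,\cdot)-\bar\mu_i\|\,\bar\mu_i(da)\le C_0Ke^{-\gamma n}.$$
In particular, the stationary sequence $(Y_{n\tau,(n+1)\tau})_n$ is mixing under each $\mathbf P^{\bar\mu_i}$. Distinct ergodic laws are mutually singular. So for all large multiples $m$ of $\tau$ there is a test $\hat\imath(Y_{0,2m})$ with $\mathbf P^{\bar\mu_i}(\hat\imath\ne i)\le1/100$ for every $i$. Fix such an $m$ that also satisfies
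$$100KC_0e^{-\gamma m/\tau}\le1/100.\tag{8}$$

Lemma 4 gives regenerations $r^{(i)}$ and a common $\delta>0$ with $\mathbf P^{\bar\mu_i}(r^{(i)}<\delta)\le2/100$. The function $\psi(a)=\mathbf P^a(r^{(\hat\imath)}<\delta)$ then satisfies $\bar\mu_i(\psi)\le3/100$ for all $i$. By (G) and (8),
$$P_m\psi\le1/20\ \text{ on }\{V\le100K\},\qquad P_{3m}V\le V/4+K.$$

Divide $[0,t]$ into $n=\lfloor t/(3m)\rfloor$ blocks of length $3m$ and a remainder. Designate the last $2m$ time units of each block. There use $r^{(\hat\imath)}$, with $\hat\imath$ computed from the observations on that interval. Use the zero regeneration elsewhere.

Apply Lemma 3 with $V_j=V(X_{3mj})$ and with $I_j$ the indicator that the $j$-th designated interval is bad. It gives $\mathbf P^x(\mathcal B)\le2\cdot0.9^nV(x)$. By (6),
$$\Delta_t(\nu)\le e^{-\delta^2n/3}+2\int\min\{1,2\cdot0.9^nV\}\,d\nu.$$
Since $V\ge1$, this proves statement 3. ∎

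**Proof of Theorem 2.** By Lemma 4 there are an integer $m\ge1$, a regeneration of length $2m$, and $\delta>0$ for which a block of length $2m$ is bad with probability at most $1/20$. Use this regeneration on consecutive blocks, and let $I_j$ indicate that block $j$ is bad.

By the Markov property, the joint law of the past up to one time and the future from $u$ time units later is within $\beta(u)$ of the product law. As $\beta$ is nonincreasing, $|\operatorname{Cov}(I_i,I_j)|\le\beta(|i-j|-1)$ for $i\ne j$.

Call a group of $s$ consecutive blocks *poor* if more than $s/10$ of them are bad. Put $q'=\min(q,1/2)$. By Chebyshev's inequality, a group is poor with probability
$$p_s\le\frac Cs\Big(1+\sum_{u=0}^{s-1}\beta(u)\Big)=O(s^{-q'}).$$

Fix an integer $J\ge5q/q'$. Designate $n=2Js$ blocks, forming $2J$ groups of size $s=\lfloor t/(4mJ)\rfloor$. On $\mathcal B$, at least $2J(\frac13-\frac1{10})\ge2J/5$ groups are poor. So at least $J/5$ of the odd groups, or at least $J/5$ of the even groups, are poor. The joint law of the groups of one parity is within $J\beta(s)$ of the product law. Therefore
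$$\mathbf P^{\bar\mu}(\mathcal B)\le2\big(2^Jp_s^{J/5}+J\beta(s)\big)=O(t^{-q}),$$
and (6) completes the proof. ∎

If only $\beta(t)\to0$ is assumed, the same argument with any fixed $J$ gives $\Delta_t(\bar\mu)\to0$. This recovers the stationary stability theorem of [22].

## 5. Proof of Theorem 3

Assume (H1) and (H2), and fix a countable dense set $E_0\subset E$. By the data processing inequality, (H2) holds with any $m\ge t_0$ in place of $t_0$.

**Lemma 5.** *Given $m\ge t_0$ and $R,\varepsilon>0$, there is $\delta>0$ with the following property. For every $z\in E$ there is a regeneration $r^z$ of length $2m$ such that*
$$\mathbf P^a\big(r^z(a,Y_{0,2m},X_{2m})<\delta\big)\le\varepsilon\qquad\text{whenever }|a-z|\le R.$$

*Proof.* Put $z'=\phi_m(z)$. We apply Lemma 2 with
$$\Lambda_1=Q_m(z,\cdot),\qquad\Lambda_2=Q_m(z',\cdot),\qquad\ell_i(a,\cdot)=dQ_m(a,\cdot)/d\Lambda_i.$$
Let $\mathbb Q_a$ be the law of $(y_1,\xi,y_2,b)=(Y_{0,m},X_m,Y_{m,2m},X_{2m})$ under $\mathbf P^a$, and let $\mathbb L=\Lambda_1\otimes\Lambda_2$. Then $d\mathbb Q_a/d\mathbb L=\ell_1\ell_2$, where $\ell_1=\ell_1(a,y_1,\xi)$ and $\ell_2=\ell_2(\xi,y_2,b)$.

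Since $u\log u\ge-1$, any two probability measures $\mu\ll\mu'$ satisfy
$$\mu\big(d\mu/d\mu'>M\big)\le\frac{\mathsf D(\mu\|\mu')+1}{\log M}\qquad(M>1).\tag{9}$$
All the following estimates are uniform over $z$ and $|a-z|\le R$. By (H1), $|\xi-z'|$ is tight under both $\mathbb Q_a$ and $\mathbb L$. Apply (9) and (H2) in both directions, directly for $\ell_1$ and conditionally on $\xi$ for $\ell_2$. This gives
$$\lim_{M\to\infty}\mathbb Q_a(\ell_1\ell_2>M)=0,\qquad\lim_{\eta\to0}\big[\mathbb L(\ell_1<\eta)+\mathbb L(\ell_2<\eta)\big]=0.$$

Choose $M$ with $\mathbb Q_a(\ell_1\ell_2>M)\le\varepsilon/2$. Under $\mathbb L$, the conditional law of $\xi$ given $(y_1,y_2,b)$ is $\rho^{y_1}$. By Markov's inequality, the $\mathbb L$-probability that one of the indicators in (7) vanishes is at most $3\mathbb L(\ell_1<\eta)+3\mathbb L(\ell_2<\eta)$. Choose $\eta$ to make this at most $\varepsilon/(4M)$, and let $r^z$ be the resulting regeneration.

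Integrating (7) over $\{r^z<\delta\}$ gives
$$\mathbb L(r^z<\delta)\le\frac{\varepsilon}{4M}+\frac{3\delta}{\eta^2}.$$
With $\delta=\varepsilon\eta^2/(12M)$ we obtain $\mathbb Q_a(r^z<\delta)\le\varepsilon/2+M\,\mathbb L(r^z<\delta)\le\varepsilon$. ∎

**Proof of (a).** After rounding, we may assume that $z_t\in E_0$. Fix $\varepsilon>0$, and choose $R$ with $\sup_t\mathbf P^\nu(|X_t-z_t|>R)\le\varepsilon$. Use blocks of length $2t_0$. On the block starting at time $s$, use the regeneration $r^{z_s}$ of Lemma 5.

Each block is bad with probability at most $2\varepsilon$, so $\mathbf P^\nu(\mathcal B)\le6\varepsilon$ by Markov's inequality. By (6), $\limsup_t\Delta_t(\nu)\le12\varepsilon$. ∎

For part (b), a minimax argument turns the Bayesian bound (3) into an observer.

**Lemma 6.** *If (3) holds, then for each $z$ there is an estimator $S^z(Y_{0,T})$ with*
$$\mathbf E^x|X_T-S^z|^2\le\theta|x-z|^2+K+1\qquad\text{for all }x.$$

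*Proof.* Let $\mathcal H$ be the Hilbert space of $E$-valued functions of $Y_{0,T}$ that are square integrable under $\mathbf P^z$. Put
$$\mathcal R_x(S)=\mathbf E^x|X_T-S|^2-\theta|x-z|^2,\qquad\mathcal C_x=\{S\in\mathcal H:\mathcal R_x(S)\le K+1\}.$$
By (1), the laws of $Y_{0,T}$ under the different $\mathbf P^x$ are equivalent. By Fatou's lemma, each convex set $\mathcal C_x$ is closed, hence weakly closed. The set $\mathcal C_z$ is bounded, hence weakly compact. It therefore suffices to show that every finite intersection $\mathcal C_{x_1}\cap\dots\cap\mathcal C_{x_n}$ is nonempty.

Let $\mathcal U$ be the set of $u\in\mathbb R^n$ such that $u_i\ge\mathcal R_{x_i}(S)$ for all $i$, for some bounded estimator $S$. This set is nonempty, convex, and closed under increasing coordinates. If it omits $(K+1,\dots,K+1)$, separation gives a probability vector $p$ with
$$\sum_ip_i\mathcal R_{x_i}(S)\ge K+1\qquad\text{for all bounded }S.$$
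Take $\nu=\sum_ip_i\delta_{x_i}$, and let $S$ run through truncations of $\hat X_T^\nu$. The left side converges to $\mathbf E^\nu\operatorname{var}\pi_T^\nu-\theta\int|x-z|^2\nu(dx)$, which is at most $K$ by (3). This is a contradiction. ∎

**Proof of (b).** Lemma 6 gives 1⇒2. Taking $z$ to be the mean of $\nu$ gives 2⇒1. The distance between two means is at most $\mathcal W_2$, so 3⇒4.

For 4⇒1, use the orthogonal decomposition
$$\mathbf E^\nu\operatorname{var}\pi_T^\nu=\mathbf E^\nu|X_T-\hat X_T^{X_0}|^2+\mathbf E^\nu|\hat X_T^{X_0}-\hat X_T^\nu|^2.$$
The first term is at most $\sup_x\mathbf E^x|X_T-\phi_T(x)|^2$. So (3) holds for any $T$ with $\varepsilon(T)\le1/2$.

We now prove 1⇒3. Put $v=1+\operatorname{var}\nu$. The constants $C,c>0$ below do not depend on $\nu$ or $t$.

*Step 1: an observer.* Given $Y_{0,s}$, the model after time $s$ has law $\mathbf P^{\pi_s^\nu}$. Hence (3) can be iterated. After enlarging $K$, we may assume that $\theta\le1/8$ and $T=2m$ with $m\ge t_0$.

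Apply Lemma 6, and round each $S^z$ to a point of $E_0$ within distance one. With a new constant $K\ge1$,
$$\mathbf E^x|X_T-S^z|^2\le\tfrac14|x-z|^2+K.$$
Choose $z_0\in E_0$ within distance one of the mean of $\nu$, and set
$$z_{j+1}=S^{z_j}(Y_{jT,(j+1)T}),\qquad V_j=|X_{jT}-z_j|^2.$$
Then
$$\mathbf E[V_{j+1}\mid\mathcal F_{jT}]\le V_j/4+K,\qquad\mathbf EV_j\le Cv.\tag{10}$$

*Step 2: total variation.* Let $L\ge1$ be a Lipschitz constant for all $\phi_s$ with $s\le T$. Fix $\omega\in(0,1/2)$ with $L^{2\omega}\,0.9^{1/4}<1$, and put
$$N=\lfloor t/T\rfloor,\qquad l=\lfloor\omega N\rfloor,\qquad n=N-l.$$
Partition $[0,t]$ at the multiples of $T$, and designate the first $n$ blocks. On the designated block starting at $jT$, use $r^{z_j}$ from Lemma 5, with $R=10\sqrt K$ and $\varepsilon=1/20$. Use the zero regeneration elsewhere.

The event $\mathcal B$ is $\mathcal F_{nT}$-measurable, and (10) gives $\mathbf E[V_j\mid\mathcal F_{nT}]\le V_n+2K$ for $j\ge n$. By Lemma 3,
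$$\mathbf E[1+V_j;\mathcal B]\le Cv\,0.9^n\qquad(n\le j\le N).\tag{11}$$
By (6), $\Delta_t(\nu)\le\mathbf E\,\Pi\le Cve^{-ct}$.

*Step 3: Wasserstein distance.* Primes denote quantities for the replica, which shares the centres $z_j$. Put $D_j=|X_{jT}-X_{jT}'|$, so that $D_j^2\le2V_j+2V_j'$. By (6), (10) and symmetry,
$$\mathbf E[D_N^2\,\Pi]\le Cve^{-\delta^2n/3}+2\,\mathbf E[D_N^2;\mathcal B'].\tag{12}$$

To bound the last term, let $\mathcal E=\{V_j>100K\text{ for all }n\le j<N\}$. When $V_j>100K$, (10) gives $\mathbf E[V_{j+1}\mid\mathcal F_{jT}]\le V_j/2$. Hence
$$\mathbf E[V_N;\mathcal E]\le Cv\,2^{-l}.$$

Put $\zeta_i=X_{(i+1)T}-\phi_T(X_{iT})$ and $\Xi=\sum_{i=n}^{N-1}(|\zeta_i|+|\zeta_i'|)$. By (H1), $\mathbf E\,\Xi^4\le Cl^4$, and $D_N\le L^l(D_j+\Xi)$ for $n\le j<N$. Outside $\mathcal E$, one such $j$ has $D_j^2\le200K+2V_j'$. In all cases, therefore,
$$D_N^2\le2V_N1_{\mathcal E}+2V_N'+L^{2l}\Big(400K+4\sum_{j=n}^{N-1}V_j'+2\,\Xi^2\Big).$$
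Take expectations on $\mathcal B'$. Use (11) for the replica, and Cauchy–Schwarz for $\Xi^2$. This gives
$$\mathbf E[D_N^2;\mathcal B']\le Cv\big(2^{-l}+(l+1)^2L^{2l}\,0.9^{n/2}\big).$$
By the choice of $\omega$, this is at most $Cve^{-ct}$. So (12) gives $\mathbf E[D_N^2\,\Pi]\le Cve^{-ct}$.

Finally, $|X_t-X_t'|\le LD_N+|\zeta|+|\zeta'|$, where $\zeta=X_t-\phi_{t-NT}(X_{NT})$. By (H1) and Cauchy–Schwarz, $\mathbf E[|\zeta|^2\,\Pi]\le C(\mathbf E\,\Pi)^{1/2}$, and likewise for $\zeta'$. Thus $\mathbf E[|X_t-X_t'|^2\,\Pi]\le Cve^{-ct}$, and Lemma 1 completes the proof. ∎

## 6. Proof of Theorem 4

We use two standard facts.

* **Föllmer's bound** (see [14]). If $u$ is progressively measurable, the law of $B+\int_0^\cdot u_s\,ds$ on $[0,1]$ has relative entropy at most $\frac12\mathbf E\int_0^1|u_s|^2ds$ with respect to Wiener measure.
* **Duncan's theorem** [8]. In the white noise model with $\mathbf E\int_0^T|h(X_s)|^2ds<\infty$, the mutual information of the paths on $[0,T]$ is
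$$I(X;Z)=\frac12\,\mathbf E\int_0^T|h(X_s)-\pi_s(h)|^2ds.$$

**Verification of (H1).** The matrix $\sigma$ is bounded in both cases. By the Gronwall and Burkholder–Davis–Gundy inequalities,
$$\sup_x\mathbf E^x\sup_{s\le T}|X_s-\phi_s(x)|^4<\infty.\tag{13}$$

**Verification of (H2).** We use coupling by change of measure, as in [25]. Let $X_0=x$. We construct a process $\tilde X$ with $\tilde X_0=x'$, $\tilde X_1=X_1$, and
$$d\tilde X=f(\tilde X)\,ds+\sigma(\tilde X)(dB+u\,ds),\qquad\mathbf E\int_0^1\big(|u|^2+|\tilde X-X|^2\big)ds\le C|x-x'|^2.$$

In case (L), controllability gives deterministic functions $e,w$, bounded by $C|x-x'|$, with $\dot e=Ae+\sigma w$, $e_0=x'-x$ and $e_1=0$. Take $\tilde X=X+e$ and $u=w+f_0(X)-f_0(\tilde X)$.

In case (E), solve for $s<1$
$$d\tilde X=f(\tilde X)\,ds+\sigma(\tilde X)\,dB-e_s\,ds,\qquad e_s=\frac{\tilde X_s-X_s}{1-s}.$$
Then
$$de=\frac{f(\tilde X)-f(X)}{1-s}\,ds+\frac{\sigma(\tilde X)-\sigma(X)}{1-s}\,dB.$$
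Both coefficients are bounded by $C|e|$. Hence $\mathbf E\sup_{s<1}|e_s|^2\le C|x-x'|^2$, and $\tilde X_1=X_1$. Take $u=-[\sigma^\top(\sigma\sigma^\top)^{-1}](\tilde X)\,e$.

In both cases, $(Z_{[0,1]},X_1)$ is the output of the model started at $x'$ and driven by
$$B+\int_0^\cdot u\,ds\qquad\text{and}\qquad W+\int_0^\cdot\big(h(X)-h(\tilde X)\big)ds.$$
Föllmer's bound and data processing give $\mathsf D(Q_1(x,\cdot)\|Q_1(x',\cdot))\le C|x-x'|^2$.

**Condition (4) implies (3).** Let $\nu$ have mean $\bar x$, and let $U\in\mathbb Z^d$ be a nearest lattice point to $X_0-\bar x$. Given $U$, the guess $h(\phi_s(\bar x+U))$ for $h(X_s)$ has bounded mean-square error, by (13). Duncan's theorem gives $I(X;Z\mid U)\le C$.

For $\varepsilon\in(0,1)$, Gibbs' inequality bounds the entropy of $U$ by $\varepsilon\mathbf E|U|^2+\log\sum_{u\in\mathbb Z^d}e^{-\varepsilon|u|^2}$. By the chain rule,
$$I(X;Z)\le2\varepsilon\operatorname{var}\nu+C_\varepsilon.$$

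Let $X'$ be a conditionally independent copy of the path $X$ given $Z_{[0,T]}$. Then
$$\mathbf E|X_T-X_T'|^2=2\,\mathbf E\operatorname{var}\pi_T^\nu,\qquad\mathbf E|X_0-X_0'|^2\le2\operatorname{var}\nu.$$
The smoothing error is at most the filtering error, so Duncan's theorem also gives
$$\mathbf E\int_0^T|h(X_s)-h(X_s')|^2ds\le4\,I(X;Z).$$

Apply (4) to $(X_0,X_0')$. Use (13) to replace $\phi_s(X_0)$ and $\phi_s(X_0')$ by $X_s$ and $X_s'$. We obtain
$$\mathbf E\operatorname{var}\pi_T^\nu\le\big((1+\varepsilon)\theta+C\varepsilon\big)\operatorname{var}\nu+C_\varepsilon,$$
with $C$ independent of $\varepsilon$ and $\nu$. For small $\varepsilon$ this is (3).

**Perturbed linear models.** If $(A,H)$ is detectable, choose $G$ so that $A-GH$ is Hurwitz. The difference $e_s=\phi_s(x)-\phi_s(x')$ satisfies
$$\dot e_s=(A-GH)e_s+G\big(h(\phi_s(x))-h(\phi_s(x'))\big)+O(1),$$
with a uniformly bounded remainder. Variation of constants gives (4) for large $T$.

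Conversely, suppose that a linear model satisfies (3). Let $x$ lie in its unobservable subspace, and let $\nu$ be uniform on $\{sx,-sx\}$. Then $X_0$ is independent of $(X_T-e^{AT}X_0,\,Z)$, so $\operatorname{var}\pi_T^\nu\ge s^2|e^{AT}x|^2$. Letting $s\to\infty$ in (3) gives $|e^{AT}x|^2\le\theta|x|^2$. So $A$ is Hurwitz on this invariant subspace, which means that $(A,H)$ is detectable. ∎

## 7. Almost sure stability and the dual system

**Proof of Corollary 5.** Put $\lambda=(\mu+\nu)/2$. By (2), both $\mathbf E^\mu\|\pi_n^\mu-\pi_n^\lambda\|$ and $\mathbf E^\nu\|\pi_n^\nu-\pi_n^\lambda\|$ are $O(e^{-cn})$. In the second case the same holds for $\mathcal W_2^2$. By Borel–Cantelli and the triangle inequality, it suffices to show that $\mathbf P_Y^\mu\ll\mathbf P_Y^\nu$.

This is clear if $\mu\ll\nu$. Under (H2) it follows from the equivalence of all the measures $Q_{t_0}(x,\cdot)$.

For $k=1$ we argue as in [22]. By (1), $\mathbf P_Y^\nu$ is equivalent to $\varphi_t\otimes\mathbf P_Y^{\nu P_t}$. Let $N$ be $\mathbf P_Y^\nu$-null. Then the set $A_t=\{x:(\varphi_t\otimes\mathbf P_Y^x)(N)>0\}$ is $\nu P_t$-null. Hence
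$$\mathbf P_Y^\mu(N)\le\mu P_t(A_t)\le\|\mu P_t-\nu P_t\|\longrightarrow0.\qquad∎$$

We close with the consequences for the dual system of Kim and Mehta. Let $F$ be a terminal function, which may depend on $Y_{0,T}$. Up to an additive constant, the initial state of their optimally controlled dual system is given by the backward map [11, 12]
$$\mathsf y_0(x)=\mathbf E^x\big[F(X_T)-\pi_T^\nu(F)\big]=\mathbf E^x\big[\pi_T^x(F)-\pi_T^\nu(F)\big].$$
For $|F|\le1$ we have $|\mathsf y_0(x)|\le2\,\mathbf E^x\|\pi_T^x-\pi_T^\nu\|\le 2$. Therefore
$$\nu(\mathsf y_0^2)\le4\,\Delta_T(\nu).$$
Likewise, if $L^{-1}\le d\mu/d\nu\le L$, then $d\pi_T^\mu/d\pi_T^\nu\le L^2$, and (2) gives
$$\mathbf E^\mu\chi^2(\pi_T^\mu\,\|\,\pi_T^\nu)\le2L^3\,\Delta_T(\nu).$$

Under the detectability conditions of Theorem 1 or Theorem 3(b), both quantities decay exponentially for priors with $\nu(V)<\infty$ or $\operatorname{var}\nu<\infty$, respectively. For finite-state signals in white noise, detectability is equivalent to stabilizability of the dual control system [11]. In that setting, stabilizability of the dual system is therefore necessary and sufficient for exponential stability of the filter.
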